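\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{notation}[subsection]{Notation}
\newtheorem{rem}[subsection]{Remark}
\newtheorem{example}[subsection]{Example}
\newtheorem{pg}[subsection]{}
\numberwithin{equation}{subsection}

\newcommand{\bF}{\mathbf{F}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bmu}{\boldsymbol{\mu}}
\newcommand{\mls}{\mathscr}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\rC}{\mathrm{C}}
\newcommand{\rF}{\mathrm{F}}
\newcommand{\rV}{\mathrm{V}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\ur}{\mathrm{ur}}
\newcommand{\sep}{\mathrm{sep}}
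\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Aut}{Aut}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[The second moment of $2$-Selmer groups]{The second moment of $2$-Selmer groups of elliptic curves in characteristic $2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $q$ be a fixed power of $2$. We prove that for elliptic curves over $\bF_q(t)$ with squarefree discriminant, ordered by height, the size of the $2$-Selmer group has average $3$ and second moment $15$, with power saving error terms. These are the values predicted by Poonen and Rains. The same holds for each parity of the Selmer rank, and for the curves with prime discriminant. In particular, each of the $2$-Selmer ranks $0$, $1$, $2$, and $3$ occurs for a positive proportion of all elliptic curves over $\bF_q(t)$.
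\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\begin{pg}
Let $K$ be a global field. Poonen and Rains \cite[Conjecture 1.1]{PR} conjectured a distribution for the Selmer groups $\Sel_2(E)$ of the elliptic curves $E$ over $K$, ordered by height. In particular, they predict that the average of $|\Sel_2(E)|^n$ is
\[
c_n:=(2+1)(2^2+1)\cdots(2^n+1).
\]
Over $\bQ$ the value $c_1=3$ is a theorem of Bhargava and Shankar \cite{BS}. Bhargava, Shankar, and Swaminathan \cite{BSS} proved that the second moment over $\bQ$ is at most $c_2=15$, and that equality would follow from a conjectural tail estimate. The conjecture also covers function fields of characteristic $2$, where $E[2]$ is not \'etale and the Selmer group is defined by flat cohomology. For these fields Achenjang \cite{Ach} bounded the first moment from above by $1+2\zeta_K(2)\zeta_K(10)$.
\end{pg}

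\begin{pg}
In this article we fix $q=2^e$ and take $K=\bF_q(t)$. We determine the first two moments exactly for the curves with squarefree discriminant, and also for the curves with prime discriminant.

An elliptic curve over $K$ has \emph{height} $d$ if its minimal discriminant, a divisor on $\bP^1$, has degree $12d$. For $d\geq 1$ let $\mls E_d$ be the set of isomorphism classes of curves of height $d$ for which this divisor is reduced. Let $\mls E_{d,r}\subset\mls E_d$ consist of the curves with exactly $r$ places of bad reduction, so that $\mls E_{d,1}$ consists of the curves with prime discriminant. Let $\mls E_d^+$ (resp. $\mls E_d^-$) be the subset of $\mls E_d$ on which the \emph{Selmer rank} $\dim_{\bF_2}\Sel_2(E)$ is even (resp. odd).
\end{pg}

\begin{pg}{\bf Statements of results.}
Our main result is the following. The field is fixed, and $q=2$ is allowed.
\end{pg}

\begin{thm}[The first two moments]\label{T:main}
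Let $\mls F_d$ be one of the sets $\mls E_d$, $\mls E_d^+$, $\mls E_d^-$, or $\mls E_{d,1}$. For every $\eps>0$ we have, as $d\to\infty$,
\begin{align*}
\frac{1}{|\mls F_d|}\sum_{E\in\mls F_d}|\Sel_2(E)|&=3+O\big(q^{-(1-\eps)d}\big),\\
\frac{1}{|\mls F_d|}\sum_{E\in\mls F_d}|\Sel_2(E)|^2&=15+O\big(q^{-(1/2-\eps)d}\big).
\end{align*}
\end{thm}

We also determine the sizes of these families. Set
\[
\mathfrak c:=\prod_v\big(1-2q^{-2\deg v}+q^{-3\deg v}\big)>0,
\]
where $v$ runs over the places of $K$.

\begin{thm}[Sizes and parity]\label{T:count}
As $d\to\infty$ we have
\[
|\mls E_d|\sim\frac{2\mathfrak c\,q^{10d+2}}{q-1},\qquad |\mls E_d^{\pm}|\sim\frac{|\mls E_d|}{2},\qquad |\mls E_{d,1}|\sim\frac{q^{10d+1}}{6d}.
\]
The Selmer rank of every $E\in\mls E_{d,r}$ is congruent to $ed+r$ modulo $2$.
\end{thm}

The number of all curves of height $d$, weighted by $1/|\Aut(E)|$, is asymptotic to $q^{10d+2}/((q-1)\zeta_K(10))$ \cite{dJ,Ach}. Thus $\mls E_d$ has weighted density $\mathfrak c\,\zeta_K(10)$. This number is positive, and equals $1-2/q+O(q^{-2})$ for large $q$.

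Once the parity is fixed, two moments come close to determining the distribution.

\begin{cor}\label{C:dist}
Let $\mls F_d$ be one of $\mls E_d^+$, $\mls E_d^-$, or $\mls E_{d,1}$. Let $P_j$ (resp. $P_{\geq j}$) be the proportion of curves in $\mls F_d$ of Selmer rank $j$ (resp. at least $j$). The following hold up to errors which tend to $0$ as $d\to\infty$.
\begin{enumerate}
\item If the Selmer ranks in $\mls F_d$ are even, then
\[
\tfrac13\leq P_0\leq\tfrac{19}{45},\qquad P_2\geq\tfrac59,\qquad P_{\geq 4}\leq\tfrac1{45}.
\]
\item If they are odd, then
\[
\tfrac56\leq P_1\leq\tfrac{151}{180},\qquad P_3\geq\tfrac{23}{144},\qquad P_{\geq 5}\leq\tfrac1{720}.
\]
\end{enumerate}
In particular, each of the Selmer ranks $0,1,2,3$ occurs for a positive proportion of all elliptic curves over $K$.
\end{cor}
\begin{proof}
Write $X=|\Sel_2(E)|$. By \ref{T:main} the averages of
\[
X-4,\quad (X-4)(X-16),\quad (X-1)(X-16),\quad (X-1)(X-4)
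\]
tend to $-1$, $19$, $-20$, and $4$. In case (1) they are at least $-3P_0$, $45P_0$, $-36P_2$, and $180P_{\geq4}$. Likewise the averages of
\[
X-8,\quad (X-8)(X-32),\quad (X-2)(X-32),\quad (X-2)(X-8)
\]
tend to $-5$, $151$, $-23$, and $1$. In case (2) they are at least $-6P_1$, $180P_1$, $-144P_3$, and $720P_{\geq5}$. The last assertion now follows from \ref{T:count}.
\end{proof}

For comparison, the Poonen--Rains distribution conditioned on odd rank has $P_1=0.8388\ldots$, and \ref{C:dist} confines $P_1$ to the interval $[0.8333,0.8389]$.

\begin{rem}
The curves in $\mls E_{d,1}$ have prime conductor. They are the analogues of the curves over $\bQ$ tabulated by Brumer and McGuinness \cite{BM}. By \ref{T:count} the parity of their Selmer ranks depends only on $q$ and $d$. If $q$ is a power of $4$ then all of them have odd Selmer rank. If $ed$ is odd, then by \ref{C:dist} at least a third of them, asymptotically, have Mordell--Weil rank $0$.
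\end{rem}

\begin{rem}
We do not prove the second moment conjecture for the family of \emph{all} elliptic curves over $K$. Our argument uses only the residue class of the discriminant modulo $a_1^4$, where $a_1$ is the first Weierstrass coefficient. At a place of type $\mathrm I_{2n}$ the Selmer condition depends on whether the reduction is split, and this is not controlled by that residue class. Our error terms are also too large to give the third moment.
\end{rem}

\begin{pg}{\bf Methods of proof.}
We do not parametrize Selmer elements by orbits of a representation. Instead we use two features of characteristic $2$.

The first is that the flat cohomology of $E[2]$ can be expressed through differential forms and the Cartier operator. Let $A$ be the divisor of $a_1$ and let $D$ be the discriminant divisor. Serre duality turns this expression into a description of $\Sel_2(E)$ by $\bF_2$-linear equations (Theorem \ref{T:selmer}). It follows that $|\Sel_2(E)|$ is a sum over pairs of Artin--Schreier characters ramified along $A$. Apart from a sign, each term is a product over the places of $D$ of Frobenius traces in a two-dimensional Artin representation.

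The second feature is that, for fixed $a_1$, the discriminant $\Delta$ is an arbitrary form of degree $12d$ lying in one of at most $q^d$ residue classes modulo $a_1^4$ (Proposition \ref{P:param}). The modulus has only a third of the degree of $\Delta$. We can therefore sum over $\Delta$ using the Riemann hypothesis for curves.

In the expansion of $|\Sel_2(E)|^n$, the terms which do not oscillate are governed by the isotropic subspaces of the symplectic space $\bF_2^{2n}$, and $c_n$ appears as the number of Lagrangian subspaces. The remaining terms contribute $O(q^{(15/2+n+\eps)d})$. This leads to the following estimate, from which we deduce \ref{T:main}.
\end{pg}

\begin{thm}\label{T:uniform}
For $n\in\{1,2\}$ and $\eps>0$ we have, uniformly in $r$,
\[
\sum_{E\in\mls E_{d,r}}|\Sel_2(E)|^n=c_n|\mls E_{d,r}|+O\big(q^{(9+\eps)d}+q^{(15/2+n+\eps)d}\big).
\]
\end{thm}

\begin{pg}{\bf Relation with prior work.}
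The closest results are those of \cite{BSS} and \cite{Ach} recalled above. First moments over function fields were studied earlier by de Jong \cite{dJ} and by H\`o, L\^e H\`ung, and Ng\^o \cite{HLN}. Bhargava, Shankar, and Wang \cite{BSW} obtain the average $3$ over all global fields of characteristic different from $2$ and $3$. Landesman \cite{Lan} and Feng, Landesman, and Rains \cite{FLR} study averages and distributions when $q\to\infty$ at fixed height, in characteristic prime to twice the order of the descent. Higher moments are also known in various families of quadratic twists, beginning with work of Heath-Brown \cite{HB}; such families have density zero. We know of no published exact value of a higher moment for a family of positive density over a fixed global field, and of no published Selmer average for the curves with prime discriminant.

Descent along Frobenius and Verschiebung in characteristic $2$ is due to Kramer \cite{Kra}. Its formulation by differential forms follows Artin and Milne \cite{AM}, Voloch \cite{Vol}, and Ulmer \cite{Ulm}, and the material of \ref{pg:cocycles} and \ref{L:kummer} is essentially theirs. The alternating form in \S\ref{S:pairing} plays the role of the Cassels--Tate pairing, for which Shukla \cite{Shu} has recently given explicit formulas in characteristic $2$, with applications to parity. We do not use those formulas. Finding the main terms of a moment through isotropic subspaces over $\bF_2$ is in the spirit of \cite{HB} and of Fouvry and Kl\"uners \cite{FK}.
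\end{pg}

\begin{pg}{\bf Organization of the article.}
Section \ref{S:curves} parametrizes $\mls E_d$ by discriminants. In \S\ref{S:selmer} we compute the Selmer group, and in \S\ref{S:pairing} we write its size as a character sum. Section \ref{S:sums} contains the analytic estimates. The main theorems are proved in \S\ref{S:proofs}, and \S\ref{S:examples} gives an example.
\end{pg}

\begin{pg}{\bf Conventions.}
We write $k=\bF_q$, and $R_n$ for the space of binary forms of degree $n$ over $k$. For a divisor $N$ on $\bP^1$ we set $L(N)=\rH^0(\bP^1,\mls O(N))\subset K$. A place $v$ has completion $K_v$ and residue field $k_v$, and $\Tr_v\colon k_v\to\bF_2$ is the absolute trace. We put $\wp(z)=z^2+z$ and write $\rC$ for the Cartier operator. Cohomology of group schemes is taken in the fppf topology, and
\[
\Sel_2(E)=\ker\Big(\rH^1(K,E[2])\to\prod_v\rH^1(K_v,E)\Big).
\]
Implied constants depend only on $q$ and $\eps$. We use the divisor bound: an effective divisor of degree at most $12d$ has $O(q^{\eps d})$ effective subdivisors. In particular $2^r\ll q^{\eps d}$ if $\mls E_{d,r}$ is nonempty.
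\end{pg}

\section{Elliptic curves with squarefree discriminant}\label{S:curves}

\begin{pg}{\bf Weierstrass models.}\label{pg:models}
A curve $E\in\mls E_d$ has a global minimal model
\[
Y^2+a_1XY+a_3Y=X^3+a_2X^2+a_4X+a_6,\qquad a_i\in R_{id}.
\]
In characteristic $2$ its discriminant is
\begin{equation}\label{E:disc}
\Delta=a_3^4+a_1^3a_3^3+a_1^4\,(a_1^2a_6+a_1a_3a_4+a_2a_3^2+a_4^2),
\end{equation}
and $j(E)=a_1^{12}/\Delta$. A common zero of $a_1$ and $\Delta$ would be a zero of $a_3$, and hence a fourfold zero of $\Delta$. As $\Delta$ is squarefree, $a_1$ is therefore nonzero and prime to $\Delta$ and to $a_3$. In particular $E$ is semistable. We write
\[
A=\sum_vm_v\,v:=\operatorname{div}(a_1),\qquad D:=\operatorname{div}(\Delta),\qquad\beta:=1/j(E).
\]
The divisors $A$ and $D$ are disjoint, and $\operatorname{div}(\beta)=D-12A$.

For $v\in A$ put $\gamma_v:=a_1^3/a_3$, and for $v\notin A$ put $\gamma_v:=0$. Let $v\in A$. Then $\gamma_v$ has valuation $3m_v$. An integral change of coordinates replaces $(a_1,a_3)$ by $(ua_1,u^3(a_3+ca_1))$ with $u$ a unit, so it does not change $\gamma_v$ modulo $\fm_v^{4m_v}$. By \eqref{E:disc},
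\begin{equation}\label{E:beta}
\beta=\gamma_v^{-4}(1+\gamma_v')\qquad\text{with}\quad\gamma_v'\equiv\gamma_v\pmod{\fm_v^{4m_v}}.
\end{equation}
\end{pg}

\begin{notation}
For each effective divisor $A$ of degree $d$ we fix an equation $a\in R_d$. Let $U_A$ be the set of generators of the $\mls O_A$-module $\mls O(3d)|_A$, so that $|U_A|=|\mls O_A^\times|\leq q^d$. For $b\in U_A$ the expression
\[
\phi(b):=b^4+a^3b^3
\]
is a well-defined generator of $\mls O(12d)|_{4A}$. Let $\mls E(A)\subset\mls E_d$ be the set of curves with $\operatorname{div}(a_1)=A$. We always scale their models so that $a_1=a$. Then $\Delta=a^{12}\beta$ is determined by $E$.
\end{notation}

\begin{prop}\label{P:param}
The map $\phi$ is injective. The map $E\mapsto\Delta$ is a two-to-one surjection from $\mls E(A)$ onto the set of squarefree $\Delta\in R_{12d}$ with $\Delta|_{4A}\in\phi(U_A)$. Moreover $\Delta|_{4A}=\phi(b)$ for $b=a_3|_A$.
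\end{prop}
\begin{proof}
If $b-b'$ has valuation $i<m_v$ at some $v\in A$, then $4i<3m_v+i$. Hence $\phi(b)-\phi(b')$ has valuation $4i<4m_v$. Thus $\phi$ is injective. The last assertion is clear from \eqref{E:disc}.

Suppose that $\Delta$ is squarefree and $\Delta|_{4A}=\phi(b)$. Lift $b$ to $a_3\in R_{3d}$ and write $\Delta=a_3^4+a^3a_3^3+a^4g$ with $g\in R_{8d}$. The form $a_3$ is prime to $a$, and $R_{2d}$ surjects onto $\mls O(2d)|_{2A}$. We can therefore write $g=a_2a_3^2+a^2a_6$ with $a_2\in R_{2d}$ and $a_6\in R_{6d}$. Taking $a_4=0$ gives a model with discriminant $\Delta$, which is minimal because $\Delta$ is squarefree.

Two curves in $\mls E(A)$ with the same $\Delta$ have the same nonzero $j$-invariant, so they differ by a quadratic twist. Both are semistable, so the twisting character is unramified everywhere and comes from $k$. Conversely, the nontrivial constant twist of $E$ has the same $A$ and $\Delta$. It is not isomorphic to $E$, as $\Aut(E_{\bar K})=\{\pm1\}$.
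\end{proof}

\section{The Selmer group via differential forms}\label{S:selmer}

In this section and the next we fix $E\in\mls E_{d,r}$ and keep the notation of \ref{pg:models}. Put $\kappa:=\dlog\beta$. This form is regular outside $D$, and has a simple pole with residue $1$ at each place of $D$. In particular $\kappa\neq0$.

\begin{pg}{\bf The flat cohomology of $E[2]$.}\label{pg:cocycles}
Over $K$ the curve has an equation
\[
y^2+xy=x^3+\alpha x^2+\beta,
\]
where $x=(a_1X+a_3)/a_1^3$ in terms of any Weierstrass model. Let $\rF\colon E\to E^{(2)}$ and $\rV\colon E^{(2)}\to E$ be the Frobenius and the Verschiebung. The kernel of $\rV$ is $\bZ/2$, generated by $(0,\beta)$. For $Q\notin\ker\rV$ the duplication formula gives
\begin{equation}\label{E:V}
x(\rV Q)=x(Q)+\beta/x(Q).
\end{equation}

The invariant derivation $\partial$ dual to $\rd x/x$ satisfies $\partial x=x$, $\partial y=y+x^2$, and $\partial^2=\partial$. Thus $\ker\rF\simeq\bmu_2$, and translation by $\ker\rF$ corresponds to the grading by the eigenvalues of $\partial$. If $x(Q)\neq0$, then $x$ is an invertible function of odd degree on the $\bmu_2$-torsor $\rF^{-1}(Q)$, so this torsor has Kummer class $x(Q)$. For $Q=(0,\beta)$ the same argument with $y$ gives the class $\beta$.

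Let $M$ be one of the fields $K$, $K_v$, or the maximal unramified extension $K_v^{\ur}$ of $K_v$. By Cartier's theorem, $\dlog$ identifies $(M^{\sep})^\times$ modulo squares with the group $\nu$ of forms $\eta\in\Omega^1_{M^{\sep}}$ satisfying $\rC\eta=\eta$. The exact sequence $0\to\bmu_2\to E[2]\to\bZ/2\to0$ therefore gives
\[
E[2](M^{\sep})=0,\qquad\rH^1(M^{\sep},E[2])=\nu/\bF_2\kappa .
\]
By the Hochschild--Serre spectral sequence, $\rH^1(M,E[2])$ is the group of Galois invariants of $\nu/\bF_2\kappa$.

If the class of $\eta$ is invariant, then $\sigma\mapsto(\sigma\eta-\eta)/\kappa$ is a character with values in $\bF_2$. By Artin--Schreier theory we can write $\eta=z\kappa+\theta$, where $\theta\in\Omega^1_M$ and $f:=\wp(z)$ lies in $M$. Since $z=z^2+f$ we have $\rC(z\kappa)=z\kappa+\rC(f\kappa)$. So the equation $\rC\eta=\eta$ is equivalent to
\begin{equation}\label{E:cocycle}
\rC(f\kappa+\theta)=\theta.
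\end{equation}
We call a pair $(f,\theta)\in M\oplus\Omega^1_M$ satisfying \eqref{E:cocycle} a \emph{cocycle}, and a pair $(\wp(h),h\kappa)$ with $h\in M$ a \emph{coboundary}. We have shown that $\rH^1(M,E[2])$ is the group of cocycles modulo coboundaries.
\end{pg}

\begin{lem}\label{L:kummer}
Let $\delta\colon E(M)\to\rH^1(M,E[2])$ be the Kummer map. For nonzero $P\in E(M)$ with $x=x(P)$, and for $Q\in E^{(2)}(M)$ outside $\ker\rV$, we have
\[
\delta(P)=(\beta/x^2,\ \dlog x),\qquad\delta(\rV Q)=(0,\ \dlog x(Q)).
\]
\end{lem}
\begin{proof}
The class $\delta(\rV Q)$ is the image of the class of $\rF^{-1}(Q)$, which gives the second formula. For the first, note that $x\neq0$ because $\beta$ is not a square. Write $P=\rV Q$ over $M^{\sep}$. By \eqref{E:V} we have $x(Q)=xz$ with $\wp(z)=\beta/x^2$. Then $\rd z=z(z+1)\kappa$, and so $\dlog x(Q)=\dlog x+(z+1)\kappa$.
\end{proof}

\begin{pg}{\bf The local conditions.}
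Fix a place $v$, and put $m=m_v$ and $M=K_v^{\ur}$. Let $\mls O$ be the valuation ring of $M$, let $\fm=(\pi)$ be its maximal ideal, and let $\Omega=\mls O\,\rd\pi$. Let $\Lambda_v$ be the group of cocycles $(f,\theta)$ over $M$ such that $f\in\fm^{-2m}$ and such that, if $v\notin D$,
\begin{equation}\label{E:local}
\theta\equiv\gamma_v\,\rd f\pmod{\fm^{2m}\Omega}.
\end{equation}
As the characteristic is $2$, we have $\rd f\in\fm^{-2m}\Omega$. So \eqref{E:local} depends only on $\gamma_v$ modulo $\fm^{4m}$.
\end{pg}

\begin{prop}\label{P:local}
The group $\Lambda_v$ has the following properties.
\begin{enumerate}
\item It contains $(\wp(h),h\kappa)$ for every $h\in\fm^{-m}$.
\item Every $f\in\fm^{-2m}$ is the first component of an element of $\Lambda_v$.
\item Its image in $\rH^1(M,E[2])$ is $\delta(E(M))$.
\end{enumerate}
\end{prop}
\begin{proof}
The ring $\mls O$ is strictly henselian, so $\wp(\mls O)=\mls O$.

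Suppose first that $m=0$. Then (1) is clear, and it implies (2). It also shows that the image of $\Lambda_v$ consists of the classes $(0,\dlog\xi)$ with $\xi\in\mls O^\times$. Here we use for $v\notin D$ that a regular logarithmic form is the $\dlog$ of a unit, and for $v\in D$ that $\beta$ is a uniformizer and $(0,\kappa)$ is a coboundary.

Since $a_1$ is a unit we may take $\alpha\in\mls O$, and then $\alpha=0$. For $\xi\in\mls O^\times$ the equation $\wp(y/\xi)=\xi+\beta^2/\xi^2$ is soluble. So $\xi=x(Q)$ for some $Q\in E^{(2)}(M)$, and $(0,\dlog\xi)=\delta(\rV Q)$. Conversely, let $P=(x,y)\in E(M)$. Then $x+\beta/x^2\in\wp(M)$. One of the two summands is integral, so both lie in $\wp(M)$. By \eqref{E:V} the two points of $\rV^{-1}(P)$ are then rational over $M$, with $x$-coordinates $\xi$ and $\beta/\xi$, say. One of these has even valuation. This is clear if $v\in D$. If $v\notin D$ then one of them has valuation $\leq0$, and the $x$-coordinate of a point on an integral Weierstrass model cannot have a pole of odd order. By \ref{L:kummer} this proves (3).

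Now suppose that $m>0$. Then $E$ has good reduction, and so has a point of order $3$ over $\mls O$. Moving this point to the origin and rescaling, we obtain a model
\[
Y^2+aXY+Y=X^3
\]
over $\mls O$, where for the rest of this proof $a$ denotes an element of valuation $m$. We may take $\gamma_v=a^3$. With $w:=aX+1$ we have
\[
\beta=\frac{1+a^3}{a^{12}},\qquad\kappa=\frac{a^2\,\rd a}{1+a^3},\qquad x=\frac{w}{a^3}.
\]
For $h\in\fm^{-m}$ we get
\[
h\kappa+a^3\,\rd\wp(h)\equiv ha^2\,\rd a+a^3\,\rd h=a^2\,\rd(ah)\equiv0\pmod{a^2\Omega},
\]
which is (1).

Let $P=(X,Y)$ be a point with $X,Y\in\mls O$, and put $h=(a^3Y+1)/(a^3w)$. Using $Y^2+wY=X^3$ we find
\[
\wp(h)=\frac{a^6X^3+a^4X+a^3+1}{a^6w^2}=\frac{\beta}{x^2}+\frac{X}{a^2}.
\]
By \ref{L:kummer}, the class $\delta(P)$ is therefore represented by $(X/a^2,\theta_P)$, where
\[
\theta_P=\dlog x+h\kappa=\frac{\rd a+a^2\,\rd X}{aw}+\frac{(a^3Y+1)\,\rd a}{aw(1+a^3)}=\frac{a\,\rd X+(Y+1)\kappa}{w}.
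\]
Modulo $a^2\Omega$ we have $\theta_P\equiv a\,\rd X=a^3\,\rd(X/a^2)$, so this cocycle lies in $\Lambda_v$. Every $X\in\mls O$ occurs, by Hensel's lemma, and this gives (2). The points with nonzero reduction generate $E(M)$, so $\delta(E(M))$ lies in the image of $\Lambda_v$.

For the opposite inclusion we may subtract one of the cocycles $(X/a^2,\theta_P)$, and so need only consider elements $(0,\theta)\in\Lambda_v$. Then $\theta=\dlog u$ for a unit $u$, and $\theta\in\fm^{2m}\Omega$. Write $u=u_0^2+\pi u_1^2$. As $\rd u=u_1^2\,\rd\pi$, we have $u_1\in\fm^m$. Hence $u/u_0^2=1+a^2X$ with $X\in\mls O$. By Hensel's lemma $X$ is the first coordinate of a point $Q$ on the model $Y^2+a^2XY+Y=X^3$ of $E^{(2)}$. Then $x(Q)=(1+a^2X)/a^6$, and so $(0,\theta)=\delta(\rV Q)$.
\end{proof}

\begin{pg}{\bf The global description.}
Let $\mls O_D=\prod_{w\in D}k_w$, and let $\Tr_D\colon\mls O_D\to\bF_2$ be the sum of the maps $\Tr_w$. For $f,f'\in L(2A)$ set
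\[
B(f,f'):=\sum_{v\in A}\Tr_v\Res_v(\gamma_vf'\,\rd f)\in\bF_2.
\]
This depends only on the $\gamma_v$ modulo $\fm_v^{4m_v}$. For fixed $A$ it therefore depends on $E$ only through $b=a_3|_A\in U_A$. Consider the $\bF_2$-vector space
\[
W:=\{(f,s)\in L(2A)\oplus\mls O_D:\ \wp(s)=f|_D\}
\]
and its subspace
\[
W_0:=\{(f,s)\in W:\ \Tr_D(sf')=B(f,f')\text{ for all }f'\in L(2A)\}.
\]
\end{pg}

\begin{thm}\label{T:selmer}
There is an exact sequence
\[
0\to L(A)\xrightarrow{\ h\mapsto(\wp(h),\,h|_D)\ }W_0\to\Sel_2(E)\to0.
\]
\end{thm}
\begin{proof}
The N\'eron model of $E$ has connected fibers. So $\rH^1(K_v,E)\to\rH^1(K_v^{\ur},E)$ is injective for all $v$ \cite[I, 3.8]{Mil}, and the Selmer conditions may be tested over the fields $K_v^{\ur}$. Let $Z$ be the group of cocycles over $K$ which lie in $\Lambda_v$ for every $v$. By \ref{P:local} (3) we have a map $Z\to\Sel_2(E)$. By \ref{P:local} (1) its kernel consists of the coboundaries of the elements $h\in L(A)$.

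This map is surjective. Indeed, by partial fractions any Selmer class has a representative $(f,\theta)$ for which all poles of $f$ have odd order. At a place $v$ it differs from an element of $\Lambda_v$ by the coboundary of some $h\in K_v^{\ur}$. If $h$ had a pole of order greater than $m_v$, then $f$ would have a pole of even order. So $(f,\theta)\in\Lambda_v$ by \ref{P:local} (1).

It remains to identify $Z$ with $W_0$. Let $(f,\theta)\in Z$ and $w\in D$. Choose $z\in K_w^{\ur}$ with $\wp(z)=f$. Then $z$ is integral and $z\kappa+\theta$ is logarithmic. Hence $\theta$ has at most a simple pole at $w$, and its residue $s_w$ satisfies $\wp(s_w)=f(w)$. This defines a map $Z\to W$, which sends the coboundary of $h$ to $(\wp(h),h|_D)$.

Now let $(f,s)\in W$. Consider the problem of finding $\theta\in\Omega^1_K$ which satisfies \eqref{E:local} at every $v\notin D$, and has at most a simple pole with residue $s_w$ at every $w\in D$. There is at most one solution, as $\rH^0(\bP^1,\Omega^1)=0$. The obstruction to its existence lies in $\rH^1(\bP^1,\Omega^1(-2A))$, which is dual to $L(2A)$ under the sum of residues. So a solution exists if and only if $(f,s)\in W_0$. In particular $Z$ injects into $W_0$.

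Finally, any solution $\theta$ satisfies \eqref{E:cocycle}. For each place $v$ there is an element $(f,\theta_v)\in\Lambda_v$ with $\theta-\theta_v$ regular at $v$. For $v\notin D$ this is \ref{P:local} (2). For $v\in D$ we take $\theta_v=z\kappa$, where $z$ is the root of $\wp(z)=f$ lifting $s_v$. Thus
\[
\rC(f\kappa+\theta)-\theta=(\rC-1)(\theta-\theta_v)
\]
is regular at every place, and so vanishes. Hence $Z\simeq W_0$.
\end{proof}

\section{An alternating pairing}\label{S:pairing}

\begin{prop}\label{P:alt}
The bilinear form on $W$ given by
\[
\big((f,s),(f',s')\big)\mapsto\Tr_D(sf')+B(f,f')
\]
is alternating.
\end{prop}
\begin{proof}
We apply the reciprocity law to the Witt vector $(f,0)$ of length $2$ and the function $\beta$. Write $K_v=k_v((\pi))$, let $\widetilde k_v$ be the ring of Witt vectors of length $2$ over $k_v$, and choose any lifts $\tilde f,\tilde\beta\in\widetilde k_v((\pi))$. By Witt's residue formula \cite{Witt} the local symbol is
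\[
I_v=\Tr_{\widetilde k_v/(\bZ/4)}\Res\big(\tilde f^{\,2}\dlog\tilde\beta\big)\in\bZ/4,
\]
and reciprocity says that $\sum_vI_v=0$. Clearly $I_v=0$ for $v$ outside $A$ and $D$.

Let $w\in D$. Take $\tilde f$ integral and $\tilde\beta$ equal to $\pi$ times a unit power series. Let $\tau$ be the Teichm\"uller lift of $s_w$. The residue is then $(\tau^2+\tau)^2=\tau^4+2\tau^3+\tau^2$. Since $\tau^4$ and $\tau^2$ have the same trace,
\[
I_w=2\Tr_w(s_w^3+s_w^2)=2\Tr_w(s_wf(w)).
\]

Let $v\in A$ and $m=m_v$. We use \eqref{E:beta}, in which the fourth power contributes nothing modulo $4$. Lift $\gamma_v'$ to $\tilde\gamma\in\pi^{3m}\widetilde k_v[[\pi]]$, and $f$ to $\tilde f\in\pi^{-2m}\widetilde k_v[[\pi]]$. The difference $\dlog(1+\tilde\gamma)-\rd\tilde\gamma$ vanishes to order at least $6m-1\geq4m$. The residue is therefore
\[
\Res(\tilde f^{\,2}\,\rd\tilde\gamma)=-2\Res(\tilde\gamma\tilde f\,\rd\tilde f),
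\]
and so $I_v=2\Tr_v\Res_v(\gamma_vf\,\rd f)$. Summing over all places gives $\Tr_D(sf)+B(f,f)=0$.
\end{proof}

\begin{notation}
Let $H_A:=L(2A)/\wp(L(A))$. This is a group of order $2q^d$. It injects into $K/\wp(K)$, so we view its elements as characters $\Gal(K^{\sep}/K)\to\bF_2$. Let $V\subset H_A$ be the kernel of
\begin{equation}\label{E:eval}
H_A\to\bF_2^{\,r},\qquad f\mapsto(\Tr_wf(w))_{w\in D}.
\end{equation}
Equivalently, $V$ is the image of $W$ in $H_A$. Let $S$ be the annihilator of the image of \eqref{E:eval}. Thus $S$ is the set of effective divisors $D_1\leq D$ such that $\sum_{w\in D_1}\Tr_wf(w)=0$ for all $f\in L(2A)$, and
\begin{equation}\label{E:sizeV}
|V|=2^{1-r}q^d\,|S|.
\end{equation}
Taking $h=1$ in \ref{T:selmer} shows that $D\in S$. So $|S|\geq2$.
\end{notation}

\begin{pg}
The form in \ref{P:alt} does not involve $s'$. Being symmetric, it does not depend on $s$ either. By \ref{T:selmer} the elements $(\wp(h),h|_D)$ with $h\in L(A)$ lie in its radical. It therefore induces an alternating form $\langle\ ,\ \rangle$ on $V$.

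For $f,f'\in L(2A)$ and a place $w\notin A$, put
\[
\lambda_{f,f'}(w):=\sum_{\substack{s\in k_w\\ \wp(s)=f(w)}}(-1)^{\Tr_w(sf'(w))},\qquad T_E(f,f'):=(-1)^{B(f,f')}\prod_{w\in D}\lambda_{f,f'}(w).
\]
The sum $\lambda_{f,f'}(w)$ is empty unless $\Tr_wf(w)=0$. In that case its two terms agree if $\Tr_wf'(w)=0$, and cancel otherwise. Hence $T_E(f,f')$ depends only on the classes $\chi,\chi'\in H_A$ of $f,f'$, and
\begin{equation}\label{E:T}
T_E(\chi,\chi')=\begin{cases}2^r(-1)^{\langle\chi,\chi'\rangle}&\text{if }\chi,\chi'\in V,\\0&\text{otherwise.}\end{cases}
\end{equation}
\end{pg}

\begin{cor}\label{C:formula}
We have
\begin{equation}\label{E:formula}
|\Sel_2(E)|=\frac{1}{4q^d}\sum_{\chi,\chi'\in H_A}T_E(\chi,\chi'),
\end{equation}
and the Selmer rank of $E$ is congruent to $ed+r$ modulo $2$.
\end{cor}
\begin{proof}
By orthogonality of characters, $|W_0|=q^{-(2d+1)}\sum_{f,f'\in L(2A)}T_E(f,f')$. Each class in $H_A$ has $q^{d+1}/2$ representatives, and $|\Sel_2(E)|=q^{-(d+1)}|W_0|$ by \ref{T:selmer}. This gives \eqref{E:formula}. By \eqref{E:T} the sum in \eqref{E:formula} equals $2^r|V|\,|V_0|$, where $V_0$ is the radical of $V$. The form is alternating, so $|V|\,|V_0|$ is a power of $4$.
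\end{proof}

\begin{defn}
A tuple $(\chi_1,\chi_1',\dots,\chi_n,\chi_n')\in H_A^{2n}$ is \emph{degenerate} if $\sum_i\chi_i\wedge\chi_i'=0$ in $\bigwedge^2H_A$. Raising \eqref{E:formula} to the $n$th power gives a sum over $H_A^{2n}$. We write
\[
|\Sel_2(E)|^n=\mls M_n(E)+\mls R_n(E),
\]
where $\mls M_n(E)$ is the contribution of the degenerate tuples.
\end{defn}

\begin{lem}\label{L:main}
For $n\in\{1,2\}$ we have $\mls M_n(E)=c_n(|S|/2)^n+O(q^{-(1-\eps)d})$.
\end{lem}
\begin{proof}
Only tuples in $V^{2n}$ contribute. The form $\langle\ ,\ \rangle$ factors through $\bigwedge^2V$, which injects into $\bigwedge^2H_A$. So $\sum_i\langle\chi_i,\chi_i'\rangle=0$ for a degenerate tuple in $V^{2n}$, and by \eqref{E:T} each such tuple contributes $(2^r/4q^d)^n$.

A tuple in $V^{2n}$ is a linear map $V^\vee\to\bF_2^{2n}$. It is degenerate exactly when its image is isotropic for the standard symplectic form. There are $c_n$ Lagrangian subspaces of $\bF_2^{2n}$, so the number of degenerate tuples is $c_n|V|^n+O(|V|^{n-1})$. By \eqref{E:sizeV} we have $2^r|V|/4q^d=|S|/2$. Therefore
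\[
\mls M_n(E)=c_n(|S|/2)^n+O\big(2^rq^{-d}|S|^{n-1}\big),
\]
and $|S|\leq2^r\ll q^{\eps d}$.
\end{proof}

\begin{lem}\label{L:exceptional}
The number of $E\in\mls E_d$ with $|S|>2$ is $O(q^{(9+\eps)d})$.
\end{lem}
\begin{proof}
The set $S$ is stable under $D_1\mapsto D-D_1$. So if $|S|>2$ there is a $D_1\in S$ of degree $i$ with $1\leq i\leq6d$. By Serre duality, as in the proof of \ref{T:selmer}, there is a form $\theta\in\rH^0(\bP^1,\Omega^1(D_1-2A))$ with residue $1$ at each place of $D_1$. This form is nonzero, and is determined by $D_1$ alone. Thus $2A$ is a subdivisor of the effective divisor $\operatorname{div}(\theta)+D_1$, which has degree $i-2$.

There are $O(q^i)$ choices for $D_1$. Each allows $O(q^{\eps d})$ choices for $A$, and then at most $q^d$ choices for $b\in U_A$. Let $\Delta_1$ be an equation of $D_1$. By \ref{P:param} the form $\Delta/\Delta_1$ is now determined modulo $a^4$. It has degree $12d-i\geq4d$, so there are $O(q^{8d-i})$ choices for it. Each $\Delta$ gives two curves. Summing over $i$ completes the proof.
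\end{proof}

\section{Character sums over discriminants}\label{S:sums}

In this section we fix an effective divisor $A=\sum m_vv$ of degree $d$. Let $\mls D(A,r)$ be the set of reduced effective divisors of degree $12d$ which are disjoint from $A$ and consist of $r$ places. Write $\Gamma=\Gal(K^{\sep}/K)$ and $\Gamma^0=\Gal(K^{\sep}/\bar kK)$.

\begin{defn}
A complex Artin representation $\rho$ of $\Gamma$ is \emph{admissible} if it has dimension at most $4$, is unramified outside $A$, and has all its upper ramification breaks at $v$ bounded by $10m_v$, for each $v\in A$. For $D\in\mls D(A,r)$ we then put
\[
\lambda_\rho(D):=\prod_{w\in D}\tr\rho(\Frob_w).
\]
\end{defn}

A tensor product of admissible representations is admissible, provided that its dimension is at most $4$.

\begin{lem}\label{L:RH}
If $\rho$ is admissible and $\rho^{\Gamma^0}=0$, then
\[
\sum_{D\in\mls D(A,r)}\lambda_\rho(D)\ll q^{(6+\eps)d}.
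\]
\end{lem}
\begin{proof}
Let $\mls L(u)=\prod_{w\notin A}\det(1-\rho(\Frob_w)u^{\deg w})^{-1}$. As $\rho^{\Gamma^0}=0$, this is a polynomial, and by Weil's theorem its inverse roots have absolute value at most $q^{1/2}$. By the Grothendieck--Ogg--Shafarevich formula \cite[Chapter 2]{Katz} its degree is
\[
\dim\rho\cdot\Big(\sum_{v\in A}\deg v-2\Big)+\sum_{v\in A}\deg v\cdot\mathrm{Swan}_v(\rho)\leq44d.
\]
Write $\log\mls L(u)=\sum_{j\geq1}\ell_ju^j/j$. The Euler product gives $|\ell_j|\leq4(q^j+1)$, and the roots give $|\ell_j|\leq44d\,q^{j/2}$. We use the first bound when $q^{j/2}\leq d$, and the second otherwise. For $0<\eps<1/2$ and $|u|\leq q^{-1/2-\eps}$ this gives $|\log\mls L(u)|\ll d^{1-2\eps}$.

For a complex number $z$ with $|z|=1$, define $G(z,u)$ by
\[
\prod_{w\notin A}\big(1+z\tr\rho(\Frob_w)u^{\deg w}\big)=\exp\big(z\log\mls L(u)\big)\,G(z,u).
\]
Then $G$ is an Euler product whose factor at $w$ is holomorphic and equal to $1+O(|u|^{2\deg w})$ for $|u|\leq q^{-1/2}$. So $G$ is holomorphic and $O(1)$ for $|u|\leq q^{-1/2-\eps}$. The sum in the lemma is the coefficient of $z^ru^{12d}$ on the left. By Cauchy's estimate it is at most $q^{12d(1/2+\eps)}\exp(O(d^{1-2\eps}))$, which suffices.
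\end{proof}

\begin{prop}\label{P:sum}
Let $\rho$ be admissible, and suppose that some commutator in $\Gamma$ acts in $\rho$ as $-1$. Then for every function $\varphi\colon U_A\to\{\pm1\}$ we have
\begin{equation}\label{E:osc}
\sum_{E\in\mls E(A)\cap\mls E_{d,r}}\varphi(b)\lambda_\rho(D)\ll q^{(13/2+\eps)d},
\end{equation}
where $b$ and $D$ are the invariants of $E$. Furthermore,
\begin{equation}\label{E:countA}
|\mls E(A)\cap\mls E_{d,r}|=2(q-1)q^{-3d}\,|\mls D(A,r)|+O\big(q^{(13/2+\eps)d}\big).
\end{equation}
\end{prop}
\begin{proof}
Let $\Cl$ be the ray class group of $\bP^1$ with modulus $4A$. The set $\Cl^i$ of classes of degree $i$ is the set of generators of $\mls O(i)|_{4A}$ modulo $k^\times$. Here the class of an effective divisor is the restriction of an equation for it. In particular $|\Cl^0|=q^{3d}|U_A|/(q-1)$.

For $c\in\Cl^{12d}$ let $g(c)$ be the sum of $\varphi(b)$ over those $b\in U_A$ for which $\phi(b)$ has class $c$. By \ref{P:param} the left side of \eqref{E:osc} equals
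\[
2\sum_{D\in\mls D(A,r)}g([D])\lambda_\rho(D).
\]
As $\phi$ is injective, each class $c$ comes from at most $q-1$ elements $b$. Hence $\sum_c|g(c)|^2\leq(q-1)|U_A|\leq q^{d+1}$.

Let $\psi$ run over the characters of $\Cl$ which are trivial on a fixed class of degree $1$. They have finite order, and their restrictions to $\Cl^{12d}$ form an orthogonal basis of the functions on that set. Write $g=\sum_\psi\hat g(\psi)\psi$. The Cauchy--Schwarz inequality and Parseval's identity give
\begin{equation}\label{E:l1}
\sum_\psi|\hat g(\psi)|\leq\Big(\sum_c|g(c)|^2\Big)^{1/2}\leq q^{(d+1)/2}.
\end{equation}
By class field theory each $\psi$ is a character of $\Gamma$ of conductor at most $4A$, and so is admissible. Our sum becomes
\[
2\sum_\psi\hat g(\psi)\sum_{D\in\mls D(A,r)}\lambda_{\rho\otimes\psi}(D).
\]
A commutator which acts as $-1$ in $\rho$ lies in $\Gamma^0$ and acts as $-1$ in every $\rho\otimes\psi$. So \ref{L:RH} applies to every inner sum, and \eqref{E:osc} follows from \eqref{E:l1}.

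For \eqref{E:countA} we make the same computation with $\rho$ and $\varphi$ trivial. A character $\psi\neq1$ is nontrivial on $\Cl^0$, and hence on $\Gamma^0$. So these characters contribute $O(q^{(13/2+\eps)d})$. The remaining coefficient is $\hat g(1)=|U_A|/|\Cl^0|=(q-1)q^{-3d}$.
\end{proof}

\begin{pg}{\bf Dihedral representations.}
We now show that \ref{P:sum} applies to the nondegenerate tuples. Consider the anticommuting matrices
\[
\mathsf X=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad\mathsf Z=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.
\]
\end{pg}

\begin{lem}\label{L:dihedral}
Let $f,f'\in L(2A)$ have classes $\chi,\chi'\in H_A$. There is an admissible two-dimensional representation $\rho_{f,f'}$ such that
\[
\tr\rho_{f,f'}(\Frob_w)=\lambda_{f,f'}(w)\quad(w\notin A),\qquad\rho_{f,f'}(\sigma)=\pm\mathsf X^{\chi(\sigma)}\mathsf Z^{\chi'(\sigma)}\quad(\sigma\in\Gamma).
\]
\end{lem}
\begin{proof}
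Let $K'$ be the \'etale algebra $K[z]/(z^2+z+f)$, and let $\xi$ be the Artin--Schreier character of $K'$ defined by $zf'$. Let $\rho_{f,f'}$ be induced from $(-1)^\xi$. If $K'$ is split, this means the sum of the two resulting characters of $\Gamma$. This representation is unramified outside $A$, and the formula for an induced character gives the stated traces.

Each $\rho_{f,f'}(\sigma)$ is a signed permutation matrix, which is antidiagonal exactly when $\chi(\sigma)=1$. The product of its nonzero entries is given by the corestriction of $\xi$. This corestriction is $\chi'$, since $\Tr_{K'/K}(zf')=f'$. This proves the second formula.

Let $v\in A$. The discriminant of $K'/K$ has exponent at most $2m_v$ at $v$. At a place above $v$ with ramification index $e'$, the function $zf'$ has a pole of order at most $3e'm_v$, so $\xi$ has conductor exponent at most $3e'm_v+1$. By the formula for the conductor of an induced representation, $\rho_{f,f'}$ has conductor exponent at most $8m_v+2\leq10m_v$ at $v$. This bounds its breaks.
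\end{proof}

\begin{cor}\label{C:remainder}
For $n\in\{1,2\}$ we have
\[
\sum_{E\in\mls E(A)\cap\mls E_{d,r}}\mls R_n(E)\ll q^{(13/2+n+\eps)d}.
\]
\end{cor}
\begin{proof}
Fix a nondegenerate tuple $(\chi_i,\chi_i')$, and choose representatives $f_i,f_i'\in L(2A)$. The representation $\rho=\bigotimes_i\rho_{f_i,f_i'}$ is admissible. By \ref{L:dihedral} the commutator of $\sigma,\tau\in\Gamma$ acts in $\rho$ as the scalar
\[
(-1)^{\sum_i(\chi_i(\sigma)\chi_i'(\tau)+\chi_i(\tau)\chi_i'(\sigma))}.
\]
The group $\Gamma$ surjects onto the dual of $H_A$, and $\sum_i\chi_i\wedge\chi_i'\neq0$. So this scalar is $-1$ for some $\sigma$ and $\tau$. Moreover
\[
\prod_iT_E(f_i,f_i')=\varphi(b)\lambda_\rho(D),\qquad\varphi(b):=(-1)^{\sum_iB(f_i,f_i')},
\]
where we use that $B$ depends on $E$ only through $b$. By \ref{P:sum} the sum of this product over $E$ is $O(q^{(13/2+\eps)d})$. There are at most $(2q^d)^{2n}$ tuples, and each has coefficient $(4q^d)^{-n}$ in $\mls R_n(E)$.
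\end{proof}

\section{Proofs of the main theorems}\label{S:proofs}

\begin{pg}{\bf Proof of \ref{T:count}.}
The assertion on parity is part of \ref{C:formula}. Put $N_{d,r}=\sum_A|\mls D(A,r)|$, where $A$ runs over the $(q^{d+1}-1)/(q-1)$ effective divisors of degree $d$. Summing \eqref{E:countA} over $A$ gives
\begin{equation}\label{E:countr}
|\mls E_{d,r}|=2(q-1)q^{-3d}N_{d,r}+O\big(q^{(15/2+\eps)d}\big).
\end{equation}
A place of degree $12d$ is disjoint from every $A$, and the number of such places is asymptotic to $q^{12d}/12d$. This gives the formula for $|\mls E_{d,1}|$.

Let $\mls Z(u)=1/((1-u)(1-qu))$ be the zeta function of $\bP^1$. The number $\sum_rN_{d,r}$ is the coefficient of $u_1^du_2^{12d}$ in
\[
\prod_v\Big(\frac{1}{1-u_1^{\deg v}}+u_2^{\deg v}\Big)=\mls Z(u_1)\mls Z(u_2)\prod_v(1-u_2^{\deg v})\big(1+u_2^{\deg v}-(u_1u_2)^{\deg v}\big).
\]
The power series given by the last product converges absolutely at $u_1=u_2=1/q$, where its value is $\mathfrak c$. By dominated convergence
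\[
\sum_rN_{d,r}\sim\mathfrak c\,\frac{q^{d+1}}{q-1}\cdot\frac{q^{12d+1}}{q-1}.
\]
Summing \eqref{E:countr} over $1\leq r\leq12d$ gives the formula for $|\mls E_d|$.

Finally, $\sum_r(-1)^r|\mls D(A,r)|$ is the coefficient of $u^{12d}$ in
\[
\mls Z(u)^{-1}\prod_{v\in A}(1-u^{\deg v})^{-1}.
\]
On the circle $|u|=q^{-1/2}$ each factor of the product has absolute value less than $4$. By the divisor bound the whole expression is $O(q^{\eps d})$ there, so the coefficient is $O(q^{(6+\eps)d})$. It follows from \eqref{E:countr} that $\sum_r(-1)^r|\mls E_{d,r}|\ll q^{(15/2+\eps)d}$. Hence $|\mls E_d^\pm|\sim|\mls E_d|/2$. \qed
\end{pg}

\begin{pg}{\bf Proof of \ref{T:uniform}.}
We have $|\mls E_d|\ll q^{10d}$ by \ref{T:count}, and $|S|\ll q^{\eps d}$ for every curve. Lemmas \ref{L:main} and \ref{L:exceptional} therefore give
\[
\sum_{E\in\mls E_{d,r}}\mls M_n(E)=c_n|\mls E_{d,r}|+O\big(q^{(9+\eps)d}\big).
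\]
Summing \ref{C:remainder} over the $O(q^d)$ divisors $A$ gives
\[
\sum_{E\in\mls E_{d,r}}\mls R_n(E)\ll q^{(15/2+n+\eps)d}.
\]
The theorem is the sum of these two estimates. \qed
\end{pg}

\begin{pg}{\bf Proof of \ref{T:main}.}
By \ref{T:count} each of the sets $\mls F_d$ is a union of at most $12d$ of the sets $\mls E_{d,r}$, and $|\mls F_d|\gg q^{10d}/d$ for large $d$. We sum \ref{T:uniform} over the relevant $r$ and divide by $|\mls F_d|$. \qed
\end{pg}

\section{An example}\label{S:examples}

\begin{example}[Prime discriminants of height one]
Let $q=2$, and let $E$ be the curve
\[
Y^2+XY+t^3Y=X^3+g(t),\qquad\deg g\leq6.
\]
Then $A$ is the place at infinity and $\Delta=t^{12}+t^9+g$. Suppose that $\Delta$ is irreducible, with a root $t_0\in\bF_{2^{12}}$. Then $|S|=2$, and $V=H_A$ has basis $1,t$. We have $B(1,t)=0$. A solution of $\wp(s)=1$ is a generator $\omega$ of $\bF_4^\times$, so
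\[
\langle1,t\rangle=\Tr_{\bF_{2^{12}}/\bF_2}(\omega t_0)=\Tr_{\bF_{2^{12}}/\bF_4}(t_0).
\]
Here the last trace lies in $\bF_2$, because $t_0$ has absolute trace $0$. By \ref{C:formula} the Selmer rank is $2$ if this trace vanishes, and is $0$ otherwise. For $g=1$ the polynomial $\Delta$ is irreducible and $t_0^3\in\bF_{16}$. The trace of $t_0$ to $\bF_{16}$ is then zero, and so $\Sel_2(E)\simeq(\bZ/2)^2$.
\end{example}

\end{document}
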